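\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\aaa}{\mathbb{A}}
\newcommand{\laz}{\mathbb{L}}
\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\CH}{\op{CH}}
\newcommand{\ck}{\mathcal{K}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{conj}[prop]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{exa}[prop]{Example}

\begin{document}

\title{The annihilator of the generic point in Algebraic Cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
To a rationally connected variety we attach an ideal of the Lazard ring. It is a stable birational
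invariant, and its part of dimension zero is the torsion order. At a prime $p$ dividing the torsion
order the ideal has a height $h$, and every stably birational model has dimension at least
$(p^h-1)/(p-1)$. We show that all heights occur at all primes. So no fixed chromatic height detects
the decomposition of the diagonal in all dimensions. Quotients of linear representations never have
height one. As an application, Saltman's $p$-group counterexamples to Noether's problem have no stably
birational model of dimension at most $p+1$, and a threefold which is stably birational to a linear
quotient has a decomposition of the diagonal.
\end{abstract}

\tableofcontents

\section{Introduction}

The Algebraic Cobordism $\Omega^*(X)$ of M.~Levine and F.~Morel \cite{LM} is a module over the
{\it Lazard ring} $\laz$. A.~Vishik \cite{Vi} proved that its relations lie in positive codimensions.
He conjectured bounds for all the syzygies, and proposed the homological dimension of this module as
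a measure of the complexity of $X$. The conjecture was proved by P.~Sechin \cite{Se}. The module itself
is not a birational invariant, since a blow-up adds the cobordism of its centre. In this article we
single out a part of it which is invariant, and find out what it says about the variety.

Let $X$ be a smooth projective rationally connected variety with generic point $\eta$, and let $x$
be a closed point. The zero-cycle $\delta=[\eta]-[x]$ on $X_{k(X)}$ has finite order. This is the
{\it torsion order} of $X$, see \cite{CL,Ka}. It equals $1$ exactly when $X$ has an integral
decomposition of the diagonal. As zero-cycles are also cobordism classes, we can form the ideal
$$
J(X)=\op{Ann}_{\laz}(\delta).
$$
It depends only on the stable birational type of $X$. If $p$ divides the torsion order, the radical
of $J(X)$ at $p$ is one of the Landweber ideals $I(p,h)=(p,v_1,\ldots,v_{h-1})$. We call $h=h_p(X)$
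the {\it height} of $X$. A Landweber exact theory sees the $p$-part of $\delta$ if and only if its
formal group law reaches height $h$ (Proposition \ref{exact}).

The height is bounded by the geometry in two ways. Every stably birational model has dimension at
least $(p^h-1)/(p-1)$, and its cobordism over $k(X)$ has homological dimension at least $h$
(Theorem \ref{dim}). And a class in $H^i(X(\cc),\zz/p)$, $i>0$, which is not supported on a divisor
forces $h\leq i$ (Theorem \ref{coniveau}).

Our main result is that for all $p$ and $m\geq 1$ there is a rationally connected variety of
dimension $p^m+m$ whose ideal at $p$ is exactly $I(p,m)$ (Theorem \ref{main}). It is not stably
rational, but the $p$-part of its obstruction $\delta$ vanishes in every theory of height less than $m$.

Height two appears in Noether's problem. The class $\delta$ of a quotient $V/G$ of a linear representation
always vanishes in $K_0$ (Theorem \ref{quot}), while in dimensions up to $p+1$ its $p$-part is detected by
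$K_0$ (Theorem \ref{low}). So a $d$-dimensional variety which is stably birational to some $V/G$ has only
primes $p\leq d-2$ in its torsion order (Corollary \ref{noether}). We also compute the graded Algebraic
Cobordism of all smooth projective threefolds over an algebraically closed field (Corollary \ref{three}).
Curves and surfaces were treated in \cite{Vi} and \cite{Se}.

The closest earlier notion is the {\it $p$-level} of a torsion Chow motive, introduced by Vishik in
\cite{ViT}, which also bounds dimensions from below. The height is a birational counterpart of it, and
it does not require the motive of $X$ to have a torsion summand. Decompositions of the diagonal of
quadrics in Morava $K$-theory are studied by A.~Lavrenov and P.~Sechin \cite{LS}. Our main tools are
Sechin's structure theorem, which rests on Vishik's Symmetric operations, and the norm varieties of
Rost and Voevodsky.

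Two limitations should be stated. The ideal $J(X)$ is proper only if the torsion order exceeds $1$.
So it separates stably irrational varieties from one another, but decides no new case of stable rationality.
And we do not find the least dimension in which height $m$ occurs. Our two estimates of it differ by
$m+1$ for $p=2$, and by a factor of about $p-1$ for odd $p$.

All fields have characteristic zero, and $k$ is algebraically closed.

\section{Zero-cycles and the Lazard ring}

In this section $Y$ is a smooth projective variety of dimension $d$ over a field $F$. We write
$\Omega_n(Y)=\Omega^{d-n}(Y)$, and grade $\laz$ by dimension. The following facts are from \cite{LM}.
The theory $\Omega^*$ is homotopy invariant, restrictions to open subsets are surjective, and
$$
\Omega_0=\CH_0,\qquad \Omega^*\otimes_{\laz}\zz=\CH^*,\qquad
\Omega^*\otimes_{\laz}\zz[\beta^{\pm1}]=K_0[\beta^{\pm1}].
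$$
The graded pieces $\Omega^*_{(r)}(Y)$ of the filtration by codimension of support are quotients of
$\CH^r(Y)\otimes_{\zz}\laz$. The last one, $\Omega^*_{(d)}(Y)$, is the submodule generated by
zero-cycles. For a smooth irreducible $B$ one has, by \cite{GV},
\begin{equation}\label{colim}
\Omega^*(Y_{F(B)})=\varinjlim\nolimits_U\,\Omega^*(U\times Y),
\end{equation}
where $U$ runs over the non-empty open subsets of $B$.

Fix a prime $p$. The classes in $\laz$ with all Chern numbers divisible by $p$ form an ideal
$I(p)=(v_0,v_1,\ldots)$, where $v_0=p$ and $\dim v_j=p^j-1$. The $v_j$ form a regular sequence, and
the ideals $I(p,n)=(v_0,\ldots,v_{n-1})$ are prime. We index them as in \cite{Se}; the index in \cite{Vi}
is smaller by one. Elements of $I(p)$ of dimension less than $p^n-1$ lie in $I(p,n)$. The same
symbols denote the localizations of these ideals at $p$.

\begin{thm}[Sechin \cite{Se}]\label{sechin}
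The module $\Omega^*_{(r)}(Y)$ is a union of graded submodules, each having a finite filtration whose
factors are free or of the form $\laz/I(q,n)\cdot e$. Here $q$ is a prime, and $e$ has codimension at
least $(q^n-1)/(q-1)$.
\end{thm}

\begin{cor}\label{height}
Let $z\in\CH_0(Y)_{(p)}$ be a non-zero torsion class. Then the radical of $\op{Ann}_{\laz_{(p)}}(z)$ is
$I(p,h)$ for some $h\geq 1$, and $d\geq (p^h-1)/(p-1)$.
\end{cor}

\begin{proof}
Localize at $p$ a filtered submodule containing $z$, and intersect the filtration with $\laz_{(p)}z$.
Each non-zero factor is an ideal in a domain $\laz_{(p)}/I(p,n)$, so its annihilator is $I(p,n)$.
Free factors do not contribute, since $z$ is torsion. Thus $\op{Ann}(z)$ lies between the product and the
intersection of the ideals which occur, and its radical is the smallest of them. The inequality holds
because $\Omega^*(Y)$ vanishes in codimensions above $d$.
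\end{proof}

We call this $h$ the {\it height} of $z$. For a graded $\laz$-algebra $A$, put
$A^*=\Omega^*\otimes_{\laz}A$.

\begin{prop}\label{exact}
Let $A$ be Landweber exact, and let $z$ have height $h$. Then $z$ vanishes in $A^*(Y)_{(p)}$ if and only if
$I(p,h)A_{(p)}=A_{(p)}$. In particular, $z$ vanishes in $K_0(Y)_{(p)}$ if and only if $h\geq 2$.
\end{prop}

\begin{proof}
The Landweber--Novikov operations make $\Omega^*(Y)$ a comodule over $MU_*MU$, see \cite{Se}.
The total operation fixes the class of a closed point, whose normal bundle is trivial. So
$\laz_{(p)}z$ is a subcomodule. The functor $-\otimes_{\laz}A$ is exact on comodules \cite{La,MR}.
Hence $A_{(p)}/\op{Ann}(z)A_{(p)}$ embeds into $A^*(Y)_{(p)}$, with $1\mapsto z$. An ideal generates
the unit ideal if and only if its radical does. Finally, in $\zz_{(p)}[\beta^{\pm1}]$ the ideal $(p)$
is proper and $(p,v_1)$ is not.
\end{proof}

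Over an algebraically closed field heights above one do not occur. This is why we will have to pass
to the function field.

\begin{prop}\label{HS}
If $\CH^r(Y)\to \op{gr}^rK_0(Y)$ is injective, then $\Omega^*_{(r)}(Y)=\CH^r(Y)\otimes_{\zz}\laz$.
\end{prop}

\begin{proof}
Compose the total Landweber--Novikov operation with the projection to $K$-theory. We get a multiplicative
operation $\Omega^*\to K_0\otimes R$, where $R=\zz[\beta^{\pm1},b_1,b_2,\ldots]$. It preserves supports.
On the $r$-th graded piece it sends $z\cdot\lambda$ to $[z]\otimes\beta^{-r}\chi(\lambda)$, where
$\chi:\laz\to R$ is given by the $K$-theory characteristic numbers. By the Hattori--Stong theorem \cite{Ha},
$\chi$ is a split injection of abelian groups. As $R$ is a free abelian group, the composite
$\CH^r(Y)\otimes\laz\to\Omega^*_{(r)}(Y)\to\op{gr}^rK_0(Y)\otimes R$ is injective.
\end{proof}

\begin{cor}\label{three}
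If $F=k$, then $\CH_0(Y)\otimes_{\zz}\laz\to\Omega_*(Y)$ is injective. If, moreover, $d\leq 3$, then
$Gr\,\Omega^*(Y)=\CH^*(Y)\otimes_{\zz}\laz$.
\end{cor}

\begin{proof}
The kernel of $\CH^r\to\op{gr}^rK_0$ is killed by $(r-1)!$, so it vanishes for $r\leq2$. That it vanishes
for $r=d$ is known, see \cite{Le}. Indeed, the Albanese map factors through $K_0(Y)$, by taking the
determinant of the transform defined by the Poincar\'e bundle. And it is injective on torsion by
Roitman's theorem \cite{Ro}.
\end{proof}

\section{The ideal of a variety}

From now on $X$ is a smooth projective rationally connected variety over $k$, and $K=k(X)$. We view the
generic point $\eta$ as a $K$-point of $X_K$. All points $x\in X(k)$ are rationally equivalent, so
$$
\delta_X=[\eta]-[x]\in\Omega_0(X_K)\qquad\text{and}\qquad J(X)=\op{Ann}_{\laz}(\delta_X)
$$
do not depend on $x$. The ideal $J(X)\cap\zz$ is generated by the torsion order $\op{Tor}(X)\geq1$.
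For $p$ dividing $\op{Tor}(X)$, let $h_p(X)$ be the height of $\delta_X$ at $p$.

\begin{prop}\label{basic}
For $\lambda\in\laz$ the following are equivalent, and the same holds $p$-locally:
\begin{itemize}
\item[$(1)$] $\lambda\in J(X)$;
\item[$(2)$] $\lambda\cdot[\eta]$ comes from $\Omega_*(X)$;
\item[$(3)$] $\lambda$ kills all zero-cycles of degree zero on $X_E$, for all extensions $E/k$.
\end{itemize}
\end{prop}

\begin{proof}
Only $(2)\Rightarrow(3)$ needs an argument. By (\ref{colim}), we have $\lambda\cdot[\Delta]=1\times c$ on
$U\times X$, for some non-empty open $U$ and some $c\in\Omega_*(X)$. Any zero-cycle $z$ on $X_E$ can be moved into
$U_E$. Applying both correspondences to it, we get $\lambda z=\deg(z)\cdot c_E$.
\end{proof}

Let $Y$ be a smooth projective variety over $k$, not necessarily connected. We say that $Y$ {\it covers}
$X$ if there is a correspondence $\Gamma$ from $Y$ to $X$ such that $[\eta]$ lies in the image of
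$\Gamma_*:\CH_0(Y_K)\to\CH_0(X_K)$. Stably birational varieties cover each other. So does the source of a
morphism $Y\to X$ with a rational section.

\begin{prop}\label{cover}
If $Y$ covers $X$, there is a zero-cycle $w$ of degree zero on $Y_K$ with $\op{Ann}_{\laz}(w)=J(X)$.
If, moreover, $Y$ is rationally connected, then $J(Y)\subset J(X)$. In particular, $J(X)$ and the
heights $h_p(X)$ are stable birational invariants.
\end{prop}

\begin{proof}
Let $\Gamma_*y=[\eta]$. The closure of $y$ is a correspondence $\Gamma'$ from $X$ to $Y$ with
$\Gamma'_*[\eta]=y$. The composite $\Gamma\circ\Gamma'$ agrees with the diagonal on $U\times X$, for some
non-empty open $U$. So it fixes $[\eta]$ and the points of $U(k)$, and hence $\delta_X$. Put
$w=\Gamma'_*\delta_X$. Then $\Gamma_*w=\delta_X$. Lift $\Gamma$ and $\Gamma'$ to cobordism. The lifts act
$\laz$-linearly, and on $\Omega_0=\CH_0$ they act as before. So $w$ and $\delta_X$ have the same
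annihilator. The second claim follows from Proposition \ref{basic}(3).
\end{proof}

\begin{thm}\label{dim}
Let $p$ divide $\op{Tor}(X)$, and let $h=h_p(X)$. If $Y$ covers $X$, then
$$
\dim Y\geq\frac{p^h-1}{p-1},
$$
and the $\laz$-module $\Omega^*(Y_K)$ has no free resolution of length less than $h$.
\end{thm}

\begin{proof}
Take $w$ from Proposition \ref{cover}. On some component of $Y$ it is non-zero at $p$, and there it has
height at least $h$. Corollary \ref{height} gives the inequality. A power of $I(p,h)$ kills $w$
$p$-locally. So $\Omega^*(Y_K)_{(p)}$ has a non-zero element killed by $I(p,h)$. The Koszul complex of
$v_0,\ldots,v_{h-1}$ now shows that $\op{Tor}^{\laz}_h(\Omega^*(Y_K),\laz/I(p,h))\neq0$.
\end{proof}

The second bound comes from Topology. We use the theorem of D.~Ravenel and W.~S.~Wilson that the
annihilator of the fundamental class
$$
\iota\in\widetilde{MU}_i(K(\zz/p,i))=\zz/p
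$$
is $I(p,i)$. See \cite[\S10]{RW}, and \cite[Appendix]{JW} for $p=2$.

\begin{thm}\label{coniveau}
Let $k=\cc$ and $i\geq1$. Suppose that $\alpha\in H^i(X(\cc),\zz/p)$ is non-zero on every non-empty
Zariski open subset. Then $J(X)\subset I(p,i)$. So $p$ divides $\op{Tor}(X)$, and $h_p(X)\leq i$.
\end{thm}

\begin{proof}
We first show that on every such open $U$ the class $\alpha$ pairs non-trivially with $MU_i(U(\cc))$.
Consider the cohomology theory $D^*(-)=\op{Hom}(MU_*(-),\qq/\zz)$, which is a module over $MU^*(-)$.
Its coefficients $D^q$ are finite sums of copies of $\qq/\zz$, and vanish for $q<0$. In the limit over
$U$, the Atiyah--Hirzebruch spectral sequences give
$$
E_2^{a,q}=H^a(K,D^q)\Longrightarrow\varinjlim\nolimits_U D^{a+q}(U(\cc)).
$$
By the norm residue theorem \cite{Voe}, the $E_2$-term is generated by products of elements of $D^q$
with the classes $(f)\in H^1(U(\cc),\zz)$ of invertible functions. These classes lift to $MU^1$, being
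pulled back from $\cc^*$. So the spectral sequence degenerates, and the edge map
$H^i(K,\qq/\zz)\to\varinjlim D^i(U(\cc))$ is injective. By the same theorem, $H^{i-1}(K,\qq/\zz)$ is
divisible, so $H^i(K,\zz/p)$ embeds into $H^i(K,\qq/\zz)$. Hence $\alpha$ is non-zero in each
$D^i(U(\cc))$, as claimed.

Now let $\lambda\in J(X)$. Then $\lambda\cdot([\Delta]-[X\times x])$ vanishes in $\Omega^*(U\times X)$ for
some $U$, and so in $MU^*((U\times X)(\cc))$. Choose a closed stably complex $i$-manifold $S\to U(\cc)$ on
which $\alpha$ has non-zero value. Pull our relation back to $S\times X(\cc)$ and push it to $X(\cc)$:
$$
\lambda\cdot([S\to X(\cc)]-[S\to x])=0\quad\text{in }MU_*(X(\cc)).
$$
The map $\alpha:X(\cc)\to K(\zz/p,i)$ sends the class in brackets to a non-zero multiple of $\iota$.
Hence $\lambda\in I(p,i)$.
\end{proof}

\section{$K$-theory and linear quotients}

By Theorem \ref{dim}, height two needs dimension at least $p+1$. For a variety defined over $k$ this
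can be improved by one. A related argument for threefolds is due to S.~Gorchinskiy \cite{Go}.

\begin{thm}\label{low}
If $\dim X\leq p+1$, then $\CH_0(X_K)_{(p)}\to K_0(X_K)_{(p)}$ is injective. So either $p$ does not divide
$\op{Tor}(X)$, or $h_p(X)=1$.
\end{thm}

\begin{proof}
The kernel is killed by $(\dim X-1)!$. So we may assume that $\dim X=p+1$, and then the kernel is killed
by $p$. It is formed by the differentials of the Brown--Gersten--Quillen spectral sequence.
After localization at $p$, a differential $d_r$ with target in a Chow group vanishes unless $p-1$ divides
$r-1$, see \cite{Me}. The group $H^0(X_K,\ck_1)=K^*$ supports no differentials. So our kernel is the image of
$$
d_p:H_{(p)}\to\CH^{p+1}(X_K)_{(p)},\qquad\text{where }H=H^1(X_K,\ck_2).
$$
This map kills $pH$. It kills the products $K^*\cdot\op{Pic}(X)$, which come from $K_1$ of divisors.
And it kills the image of $H^1(X,\ck_2)$, because $\CH_0(X)=\zz$ has no torsion. We show that these three
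subgroups generate $H$.

By the Merkurjev--Suslin theorem, $H/pH$ embeds into $H^3_{et}(X_K,\zz/p)$, and its image vanishes at the
generic point of $X_K$, see \cite{Su}. As $H^1_{et}(X,\zz/p)=0$, the K\"unneth formula reads
$$
H^3_{et}(X_K)=H^3(K)\,\oplus\,\bigl(H^1(K)\otimes H^2_{et}(X)\bigr)\,\oplus\,H^3_{et}(X).
$$
Let $u\in H$. Its first component is zero, since $u$ restricts to zero on the $K$-point $x$. Spread $u$ out to
$U\times X$ and subtract its restriction to a point of $U(k)$. This removes the third component.
After subtracting an element of $K^*\cdot\op{Pic}(X)$, we are left with $\sum a_i\otimes w_i$. Here
$a_i\in K^*/K^{*p}$, and the $w_i$ are linearly independent modulo $\op{Pic}(X)/p$, and hence in $H^2(k(X))$.

This sum vanishes in $H^3(k(X\times X))$. Its residue along $D\times X$, for a prime divisor $D\subset X$,
is $\sum\op{ord}_D(a_i)\,w_i$. Since $k$ is algebraically closed, $H^2(k(X))$ embeds into $H^2(k(D\times X))$.
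So $p$ divides all the $\op{ord}_D(a_i)$. Thus $a_i\in H^1_{et}(X,\zz/p)=0$, and $u\in pH$.
The last claim follows from Proposition \ref{exact}.
\end{proof}

By a {\it linear quotient} we mean a smooth projective model of the field $k(V)^G$, where $V$ is a
generically free representation of a linear algebraic group $G$.

\begin{thm}\label{quot}
If $X$ is a linear quotient, then $h_p(X)\geq2$ for all $p$ dividing $\op{Tor}(X)$.
\end{thm}

\begin{proof}
Choose a non-empty $G$-stable open $U\subset V$ which is a $G$-torsor over an open subset $U/G$ of $X$.

Suppose first that $G$ is finite. Put $P=\pp(V\oplus k)$. Take a smooth projective $G$-variety $W$ with an
equivariant birational morphism $\sigma:W\to P$ which is an isomorphism over $U$, such that $U\to X$ extends
to $\pi:W\to X$. Consider the map
$$
\Phi=(R\pi_*L\sigma^*(-))^G:K_0^G(P_K)\to K_0(X_K).
$$
The fibre over a $K$-point $u$ of $U/G$ is a $G$-torsor $T_u\subset V_K$, and
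$\Phi[\mathcal O_{T_u}]=[\mathcal O_u]$. Push the structure sheaf forward along the finite map
$$
T_u\times\aaa^1\to P_K\times\aaa^1,\qquad (v,t)\mapsto(tv,t).
$$
We get an equivariant sheaf, flat over $\aaa^1$. Its fibre at $1$ is $\mathcal O_{T_u}$. Its fibre at $0$
is the representation $K[T_u]$ placed at the origin. By the normal basis theorem, this is the regular
representation. So, by homotopy invariance, $[\mathcal O_{T_u}]$ does not depend on $u$. Taking $u=\eta$ and
$u=x$, we see that $\delta_X$ vanishes in $K_0(X_K)$. Now apply Proposition \ref{exact}.

For general $G$, there is a finite subgroup $S$ such that $H^1(E,S)\to H^1(E,G)$ is surjective for all
extensions $E/k$, see \cite{CGR}. So the generic fibre of $U\to U/G$ reduces to $S$. This means that
$U/S\to U/G$ has a rational section. Hence a model $Y$ of $V/S$ covers $X$, and $J(Y)\subset J(X)$.
\end{proof}

\begin{cor}\label{noether}
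Let $X$ have dimension $d$ and be covered by a linear quotient, for example, be stably birational to one.
Then every prime dividing $\op{Tor}(X)$ is at most $d-2$. In particular, if $d\leq3$, then $X$ has an
integral decomposition of the diagonal.
\end{cor}

\begin{proof}
Proposition \ref{cover} and Theorem \ref{quot} give $h_p(X)\geq2$. So $d\geq p+2$ by Theorem \ref{low}.
\end{proof}

\begin{exa}
Let $k=\cc$. For every $p$, D.~Saltman \cite{Sa} found a $p$-group whose linear quotient $X$ has an element of
order $p$ in $\op{Br}(X)$. This element lifts to a class in $H^2(X(\cc),\zz/p)$ to which
Theorem \ref{coniveau} applies. So $h_p(X)=2$, and $X$ is not stably birational to any variety of dimension
at most $p+1$. The same holds for every finite group with $p$-torsion in its Bogomolov multiplier.

The Artin--Mumford threefold \cite{AM} also has a non-trivial Brauer group, of $2$-primary order, but its
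height is one. It is not covered by any linear quotient.
\end{exa}

\section{Varieties of arbitrary height}

\begin{thm}\label{main}
For every prime $p$ and every $m\geq1$ there is a smooth projective rationally connected variety $X$ over $k$,
of dimension $p^m+m$, with
$$
J(X)_{(p)}=I(p,m).
$$
For $p=2$ it can be chosen unirational, with $J(X)=I(2,m)$.
\end{thm}

Our $X$ will be a family of norm varieties over a rational base. Let $F$ contain $k$, and let
$s=(a_1,\ldots,a_{m+1})\in H^{m+1}(F,\zz/p)$ be a non-zero symbol. Its {\it standard norm variety} $Q$ is
smooth and projective, of dimension $p^m-1$. It has the following properties.
\begin{itemize}
\item[(N1)] The symbol $s$ vanishes over $F(Q)$, and $Q$ has a closed point of degree prime to $p$ over
every extension where $s$ vanishes. The class $[Q]\in\laz_{(p)}$ is a unit multiple of $v_m$ modulo $I(p,m)$.
See \cite{SJ}.
\item[(N2)] The kernel of $H^{m+1}(F,\zz/p)\to H^{m+1}(F(Q),\zz/p)$ is generated by $s$. See \cite{OVV,MS}.
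\item[(N3)] The Chow motive of $Q$ with coefficients in $\zz_{(p)}$ has a direct summand, the {\it Rost motive},
which over $F(Q)$ is the sum of the Tate motives of dimensions $0,b,\ldots,(p-1)b$, where $b=(p^m-1)/(p-1)$.
The degree map $\CH_0(Q_{F(Q)})_{(p)}\to\zz_{(p)}$ is an isomorphism. See \cite{Voe,KM}.
\item[(N4)] The variety $Q$ is rationally connected. See \cite{As}.
\end{itemize}
For $p=2$ one can take the quadric $\langle\!\langle a_1,\ldots,a_m\rangle\!\rangle\perp\langle-a_{m+1}\rangle$.

\begin{prop}\label{kill}
Let $F$ be a finitely generated purely transcendental extension of $k$, and let $X$ be a smooth projective
model of $K=F(Q)$. Then $I(p,m)\subset J(X)_{(p)}$.
\end{prop}

\begin{proof}
By Proposition \ref{cover}, we may assume that $X$ has a morphism to a projective space with generic fibre
$Q$. It is rationally connected by (N4) and \cite{GHS}. We localize all groups at $p$.

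Let $\varepsilon:\Omega_*(Q)\to\laz_{(p)}$ be the push-forward. Since $s\neq0$, the degrees of all closed
points of $Q$ are divisible by $p$. So the image of $\varepsilon$ lies in $I(p)$.

Fix $0\leq j<m$. Let $W$ be the norm variety of $(a_1,\ldots,a_{j+1})$; for $j=0$ this means
$\op{Spec}F(\sqrt[p]{a_1})$. The symbol $s$ vanishes over $F(W)$. By (N1), there is a smooth projective $W'$ with
a map to $Q$, and a generically finite map to $W$ of degree $e$ prime to $p$. By the generalized degree formula
\cite{LM}, $[W']-e[W]$ lies in the ideal generated by the varieties of smaller dimension which map to $W$.
This ideal is contained in $I(p,j)$. So the class $c=[W'\to Q]$ has dimension $p^j-1$, and
$\varepsilon(c)$ is a unit multiple of $v_j$ modulo $I(p,j)$.

Projectors and isomorphisms lift from Chow motives to cobordism motives, see \cite{VY}. Let $\rho$ be a
cobordism projector on $Q$ lifting the Rost motive. By (N3), $\rho\,\Omega_*(Q_K)$ is a free module with
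generators of dimensions $0,b,\ldots,(p-1)b$. The group $\Omega_0(Q_K)$ is free of rank one on the
generic point $\eta_Q$, and $\rho$ acts on it as a non-zero idempotent. So $[\eta_Q]$ is the generator of
dimension $0$. Since $p^j-1<b$, we get
$$
(\rho c)_K=\lambda_j\cdot[\eta_Q],\qquad\text{where }\lambda_j=\varepsilon(\rho c).
$$

Let us compute $\lambda_j$. The correspondence $\varepsilon\circ\rho$ from $Q$ to a point is a class
$\the 
\in\Omega^0(Q)$, and $\lambda_j=\varepsilon(\theta\cdot c)$. As $\rho$ fixes $[\eta_Q]$, the image of $\theta$ in
$\CH^0(Q)$ is $1$. So $\theta-1$ is an $\laz$-linear combination of classes of positive codimension. Hence
$\lambda_j-\varepsilon(c)$ lies in the ideal generated by elements of $I(p)$ of dimension less than $p^j-1$,
and so in $I(p,j)$. It follows that $\lambda_0,\ldots,\lambda_{m-1}$ generate $I(p,m)$.

Finally, the map $Q\to X$ gives an $F$-morphism $Q\to X_F$, which takes $\eta_Q$ to $\eta$. So
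$\lambda_j\cdot[\eta]$ comes from $\Omega_*(X_F)$. Since $F/k$ is purely transcendental,
$\Omega_*(X)\to\Omega_*(X_F)$ is surjective, by (\ref{colim}) and homotopy invariance.
Proposition \ref{basic} gives $\lambda_j\in J(X)_{(p)}$.
\end{proof}

It remains to choose $s$ so that $J(X)_{(p)}$ is proper. We use the method of J.-L.~Colliot-Th\'el\`ene and
M.~Ojanguren \cite{CTO}, extended to higher degrees by A.~Asok \cite{As} and S.~Schreieder \cite{Sch}.

Let $F$ be the function field of $\pp^m\times\pp^1$, with coordinates $(x_0:\ldots:x_m)$ and $(t_0:t_1)$.
Choose a multiple $N>m$ of $p$, and put
$$
M=x_0^{N-m}x_1\cdots x_m,\qquad l_1=\sum_{i=0}^m x_i,\qquad l_2=\sum_{i=0}^m(i+1)x_i,
$$
$$
g_1=t_0l_1^N+t_1M,\qquad g_2=t_1l_2^N+t_0M,\qquad
f_1=\frac{g_1}{t_0l_1^N},\qquad f_2=\frac{g_2}{t_1l_2^N}.
$$
Let $\gamma=(x_1/x_0,\ldots,x_m/x_0)\in H^m(F,\zz/p)$, and let $\alpha_i=\gamma\cdot(f_i)$.

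\begin{prop}\label{symbols}
The classes $\alpha_1$ and $\alpha_2$ are linearly independent. At every discrete valuation of $F$ over $k$,
at least one of them has zero residue.
\end{prop}

\begin{proof}
Along $t_0=0$ the residue of $\alpha_1$ is $\pm\gamma\neq0$, and that of $\alpha_2$ is zero. Along $t_1=0$
the roles are reversed. This proves the first claim.

Let $z\in\pp^m\times\pp^1$ be the centre of a valuation, and suppose that exactly $r$ of the $x_i$ vanish at
$z$. Consider the divisors $D_1=\{t_0g_1=0\}$ and $D_2=\{t_1g_2=0\}$.

Suppose that $z\notin D_1$. If $r=0$, then $f_1$ equals $g_1/(t_0x_0^N)$ up to a $p$-th power, so $\alpha_1$ is a
symbol of units. If $r>0$, then $M$ vanishes at $z$, so $f_1$ is a unit with value $1$, and is a $p$-th power in
the completion. In both cases $\alpha_1$ has zero residue. The case $z\notin D_2$ is symmetric.

Now let $z\in D_1\cap D_2$. The $r$ vanishing coordinates cut out a subvariety $\pp^{m-r}\times\pp^1$.
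On it, $D_1$ and $D_2$ restrict to divisors without a common component. For $r=0$ this holds because $g_1$ and
$g_2$ are irreducible and not proportional. For $r>0$ these divisors are $\{t_0l_1=0\}$ and $\{t_1l_2=0\}$,
where the restricted forms $l_1,l_2$ are non-zero, and are not proportional if $r<m$. So the residue field
$k(z)$ has transcendence degree less than $m-r$.

Choose $j$ with $x_j(z)\neq0$. Up to sign, $\gamma$ is the symbol of the functions $x_i/x_j$, $i\neq j$, and
$m-r$ of them are units at $z$. Their symbol vanishes over $k(z)$, by cohomological dimension. By Hensel's lemma
it vanishes over the completion. So both residues are zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Q$ be the norm variety of the non-zero symbol
$$
s=\alpha_1+\alpha_2=\gamma\cdot(f_1f_2),
$$
and let $X$ be a smooth projective model of $K=F(Q)$. Its dimension is $(m+1)+(p^m-1)$.

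Over $K$ we have $\alpha_1=-\alpha_2$. A discrete valuation of $K$ over $k$ is trivial or discrete on $F$. So this
class is unramified, by Proposition \ref{symbols}. It is non-zero by (N2). The torsion order kills unramified
cohomology of positive degree, see \cite{Ka}. Hence $p$ divides $\op{Tor}(X)$, and $h=h_p(X)$ is defined.
Proposition \ref{kill} gives
$$
I(p,m)\subset J(X)_{(p)}\subset I(p,h).
$$
For $m\geq2$ we have $p^m+m<(p^{m+1}-1)/(p-1)$, so $h\leq m$ by Theorem \ref{dim}. For $m=1$ the same follows
from Theorem \ref{low}. Thus $J(X)_{(p)}=I(p,m)$.

Let $p=2$, and take the quadric for $Q$. It is isotropic over the rational field $F(\sqrt{x_1/x_0})$.
So $X$ has a unirational parametrization of degree $2$. Then $2\in J(X)$, and so $J(X)=I(2,m)$.
\end{proof}

Together with Propositions \ref{exact} and \ref{cover} and Theorem \ref{dim}, this gives:

\begin{cor}
Let $X_m$ be the variety of Theorem \ref{main}, for a fixed $p$.
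\begin{itemize}
\item[$(1)$] It has no integral decomposition of the diagonal. But $\delta_{X_m}$ vanishes $p$-locally in every
theory $A^*$ in which one of $v_0,\ldots,v_{m-1}$ is invertible. This includes the Morava $K$-theories $K(j)$
for $j<m$, and $K_0$ if $m\geq2$.
\item[$(2)$] Every variety $Y$ stably birational to $X_m$ has dimension at least $(p^m-1)/(p-1)$. If $Y$ is smooth
and projective, its cobordism over $k(X_m)$ has homological dimension at least $m$.
\item[$(3)$] The variety $X_n$ does not cover $X_m$ for $n>m$.
\end{itemize}
\end{cor}

Theorem \ref{coniveau} concerns only those unramified classes which extend to cohomology classes of $X$.
We expect that this restriction can be dropped, but we have no proof.

\begin{conj}\label{conj}
If $H^i_{nr}(X,\zz/p)\neq0$ for some $i\geq1$, then $h_p(X)\leq i$.
\end{conj}

The varieties $X_m$ have height $m$ and an unramified class of degree $m+1$, in agreement with this.
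We also have:

\begin{prop}
Over $\cc$, Conjecture \ref{conj} holds for $i\leq2$, and whenever $\dim X<(p^{i+1}-1)/(p-1)$.
\end{prop}

\begin{proof}
Unramified classes of degree at most $2$ extend to $X$, so Theorem \ref{coniveau} applies to them.
The second case follows from Theorem \ref{dim}.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AM} M.~Artin, D.~Mumford, {\it Some elementary examples of unirational varieties which are not
rational}, Proc. London Math. Soc. 25 (1972).
\bibitem{As} A.~Asok, {\it Rationality problems and conjectures of Milnor and Bloch--Kato}, Compositio Math.
149 (2013).
\bibitem{CL} A.~Chatzistamatiakou, M.~Levine, {\it Torsion orders of complete intersections}, Algebra Number
Theory 11 (2017).
\bibitem{CGR} V.~Chernousov, P.~Gille, Z.~Reichstein, {\it Resolving $G$-torsors by abelian base extensions},
J. Algebra 296 (2006).
\bibitem{CTO} J.-L.~Colliot-Th\'el\`ene, M.~Ojanguren, {\it Vari\'et\'es unirationnelles non rationnelles:
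au-del\`a de l'exemple d'Artin et Mumford}, Invent. Math. 97 (1989).
\bibitem{GV} S.~Gille, A.~Vishik, {\it Rost nilpotence and free theories}, arXiv:1804.04703.
\bibitem{Go} S.~Gorchinskiy, {\it Integral Chow motives of threefolds with $K$-motives of unit type},
Bull. Korean Math. Soc. 54 (2017).
\bibitem{GHS} T.~Graber, J.~Harris, J.~Starr, {\it Families of rationally connected varieties},
J. Amer. Math. Soc. 16 (2003).
\bibitem{Ha} A.~Hattori, {\it Integral characteristic numbers for weakly almost complex manifolds},
Topology 5 (1966).
\bibitem{JW} D.~C.~Johnson, W.~S.~Wilson, {\it The Brown--Peterson homology of elementary $p$-groups},
Amer. J. Math. 107 (1985).
\bibitem{Ka} B.~Kahn, {\it Torsion order of smooth projective surfaces}, Comment. Math. Helv. 92 (2017).
\bibitem{KM} N.~Karpenko, A.~Merkurjev, {\it On standard norm varieties}, Ann. Sci. \'Ec. Norm. Sup\'er.
46 (2013).
\bibitem{La} P.~Landweber, {\it Homological properties of comodules over $MU_*(MU)$ and $BP_*(BP)$},
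Amer. J. Math. 98 (1976).
\bibitem{LS} A.~Lavrenov, P.~Sechin, {\it Invertible Morava motives in quadrics}, preprint (2025).
\bibitem{Le} M.~Levine, {\it Zero-cycles and $K$-theory on singular varieties}, Proc. Sympos. Pure Math.
46, Part 2 (1987).
\bibitem{LM} M.~Levine, F.~Morel, {\it Algebraic cobordism}, Springer, 2007.
\bibitem{Me} A.~Merkurjev, {\it Adams operations and the Brown--Gersten--Quillen spectral sequence}, in:
Quadratic forms, linear algebraic groups, and cohomology, Springer, 2010.
\bibitem{MS} A.~Merkurjev, A.~Suslin, {\it Motivic cohomology of the simplicial motive of a Rost variety},
J. Pure Appl. Algebra 214 (2010).
\bibitem{MR} H.~Miller, D.~Ravenel, {\it Morava stabilizer algebras and the localization of Novikov's
$E_2$-term}, Duke Math. J. 44 (1977).
\bibitem{OVV} D.~Orlov, A.~Vishik, V.~Voevodsky, {\it An exact sequence for $K^M_*/2$ with applications to
quadratic forms}, Ann. of Math. 165 (2007).
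\bibitem{RW} D.~Ravenel, W.~S.~Wilson, {\it The Morava $K$-theories of Eilenberg--MacLane spaces and the
Conner--Floyd conjecture}, Amer. J. Math. 102 (1980).
\bibitem{Ro} A.~Roitman, {\it The torsion of the group of $0$-cycles modulo rational equivalence},
Ann. of Math. 111 (1980).
\bibitem{Sa} D.~Saltman, {\it Noether's problem over an algebraically closed field}, Invent. Math. 77 (1984).
\bibitem{Sch} S.~Schreieder, {\it On the rationality problem for quadric bundles}, Duke Math. J. 168 (2019).
\bibitem{Se} P.~Sechin, {\it On the structure of Algebraic Cobordism}, Adv. Math. 333 (2018); arXiv:1712.03871.
\bibitem{Su} A.~Suslin, {\it Torsion in $K_2$ of fields}, K-Theory 1 (1987).
\bibitem{SJ} A.~Suslin, S.~Joukhovitski, {\it Norm varieties}, J. Pure Appl. Algebra 206 (2006).
\bibitem{Vi} A.~Vishik, {\it Algebraic Cobordism as a module over the Lazard ring}, Math. Ann. 363 (2015);
arXiv:1409.0156.
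\bibitem{ViT} A.~Vishik, {\it Torsion motives}, Int. Math. Res. Not. (2023).
\bibitem{VY} A.~Vishik, N.~Yagita, {\it Algebraic cobordisms of a Pfister quadric}, J. London Math. Soc.
76 (2007).
\bibitem{Voe} V.~Voevodsky, {\it On motivic cohomology with $\zz/l$-coefficients}, Ann. of Math. 174 (2011).
\end{thebibliography}

\end{document}
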